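\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\ex}{ex}

\title{Random Bilinear Maps\\ and the Cube with a Diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use random bilinear maps to construct $n$-vertex graphs with $\Omega(n^{53/35})$ edges and no copy of the cube with a long diagonal, improving on the exponent $3/2$ given by the deletion method. More generally, we show that a bipartite graph with a dominating edge has extremal number $O(n^{3/2})$ if and only if it is $2$-degenerate, which gives a converse to a theorem of Erd\H{o}s and Simonovits.
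\end{abstract}

\section{Introduction}

For a graph $H$, let $\ex(n,H)$ be the largest number of edges in an $n$-vertex graph with no copy of $H$. If $H$ has $v$ vertices and $e\ge2$ edges, then deleting an edge from each copy of $H$ in a random graph shows that
\begin{equation}\label{deletion}
\ex(n,H)=\Omega\left(n^{2-\frac{v-2}{e-1}}\right).
\end{equation}
For most bipartite graphs, and most $d$-partite $d$-uniform hypergraphs, no construction is known that beats the deletion method by a power of $n$. One exception is the Erd\H{o}s box problem, where Conlon, Pohoata and Zakharov~\cite{CPZ}, building on work of Gunderson, R\"odl and Sidorenko~\cite{GRS}, obtained such a gain in every uniformity by using random multilinear maps. Menezes~\cite{Men3,Men4} has since improved their bounds in uniformities three and four with explicit constructions in characteristic two.

We study the same question for the graphs that arise in Tur\'an's problem on the cube $Q_3$. Given a bipartite graph $F$ with parts $X$ and $Y$, form $F^*$ by adding two adjacent vertices, one joined to all of $X$ and the other to all of $Y$. These are exactly the bipartite graphs with a \emph{dominating edge}, that is, an edge such that every vertex is adjacent to one of its ends. For example, $C_4^*=K_{3,3}$, while $C_6^*$ is the graph $Q_3^+$ obtained from $Q_3$ by joining two antipodal vertices. The reduction theorem of Erd\H{o}s and Simonovits~\cite{ES}, together with the even cycle theorem~\cite{BS}, gives the following bounds.

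\begin{theorem}[Erd\H{o}s--Simonovits]\label{upper}
If $F$ is a forest, then $\ex(n,F^*)=O(n^{3/2})$. For any $k\ge2$,
\[
\ex(n,C_{2k}^*)=O\left(n^{\frac32+\frac1{4k-2}}\right).
\]
\end{theorem}

For $k=2$, Brown's construction~\cite{Brown} shows that this is tight. The case $k=3$ is the well-known bound $\ex(n,Q_3)\le\ex(n,Q_3^+)=O(n^{8/5})$ (see also~\cite{FS,PS}). Much less is known from below when $k\ge3$. Since $C_{2k}^*$ has $2k+2$ vertices and $4k+1$ edges, \eqref{deletion} gives $\Omega(n^{3/2})$, as do the extremal $C_4$-free graphs. Bohman and Keevash's analysis of the $H$-free process~\cite{BK} adds a factor of $(\log n)^{1/4k}$. To our knowledge, it was not known for any $k\ge3$ whether the exponent exceeds $3/2$. Our main result says that it always does, and that the excess has order $1/k$, as in Theorem~\ref{upper}.

\begin{theorem}\label{main}
For any $k\ge2$,
\[
\ex(n,C_{2k}^*)=\Omega\left(n^{\frac32+\frac1{24k-2}}\right).
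\]
The same bound holds if $C_4^*,C_6^*,\ldots,C_{2k}^*$ are all forbidden.
\end{theorem}

\begin{corollary}\label{cube}
The cube with a long diagonal satisfies $\ex(n,Q_3^+)=\Omega(n^{53/35})$.
\end{corollary}

The table below compares the bounds for small $k$, with an entry $\delta$ standing for $n^{3/2+\delta}$.

\begin{center}
\begin{tabular}{|r|r|r|r|}
\hline
$k$ & Deletion & Theorem~\ref{main} & Upper bound\\
\hline
3 & 0 & $1/70$ & $1/10$\\
4 & 0 & $1/94$ & $1/14$\\
5 & 0 & $1/118$ & $1/18$\\
6 & 0 & $1/142$ & $1/22$\\
\hline
\end{tabular}
\end{center}

Erd\H{o}s and Simonovits conjectured that a bipartite graph $H$ has $\ex(n,H)=O(n^{3/2})$ if and only if it is $2$-degenerate, that is, it has no subgraph of minimum degree at least three. Janzer~\cite{Janzer} showed that this is false in general. However, $F^*$ is $2$-degenerate exactly when $F$ is a forest, and otherwise it contains some $C_{2k}^*$. Theorems~\ref{upper} and~\ref{main} therefore prove the conjecture for these graphs.

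\begin{corollary}\label{dichotomy}
Let $H$ be a bipartite graph with a dominating edge. If $H$ is $2$-degenerate, then $\ex(n,H)=O(n^{3/2})$. Otherwise, $\ex(n,H)=\Omega(n^{3/2+\varepsilon})$ for some $\varepsilon=\varepsilon(H)>0$.
\end{corollary}

There is also a consequence for counting. Let $m_2(H)$ be the maximum of $(e(H')-1)/(v(H')-2)$ over subgraphs $H'$ of $H$ with at least three vertices. Ferber, McKinley and Samotij~\cite[Theorem~9]{FMS} proved that if $\ex(n,H)=\Omega(n^{2-1/m_2(H)+\varepsilon})$ for some $\varepsilon>0$, then there are $2^{O(\ex(n,H))}$ labeled $H$-free graphs on $n$ vertices for infinitely many $n$. Deleting the dominating edge from $C_{2k}^*$ leaves a planar bipartite graph, so $m_2(C_{2k}^*)=2$ and their theorem applies.

\begin{corollary}\label{counting}
For any $k\ge2$, there is a constant $C$ such that, for infinitely many $n$, the number of $C_{2k}^*$-free graphs with vertex set $\{1,\ldots,n\}$ is at most $2^{C\cdot\ex(n,C_{2k}^*)}$.
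\end{corollary}

From~\cite{CPZ,GRS} we take the idea of making the forbidden copies come in large families, so that the expected number of copies overstates the chance of finding one. In~\cite{CPZ}, the families come from linearity over a large field $\F_q$. Here such linearity would create large complete bipartite subgraphs. We instead use maps $B(x,y)$ that are bilinear only over $\F_2$, but satisfy $B(\lambda x,\lambda^{-1}y)=B(x,y)$ for all $\lambda\in\F_q^\times$. We do not improve the bounds for the box problem itself, and our argument needs the diagonal: it does not decide whether $\ex(n,Q_3)$ has exponent greater than $3/2$.

\section{New lower bounds for graphs with a dominating edge}

\subsection{Linear algebra preliminaries}

We use two standard facts. First, a uniformly random $\F_2$-linear map into a finite $\F_2$-space $W$ vanishes on a given $r$-dimensional subspace with probability $|W|^{-r}$. Second, by the Schwartz--Zippel lemma, a non-zero polynomial of degree $D$ in $m$ variables has at most $DQ^{m-1}$ zeros in $\F_Q^m$.

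Let $U$ and $V$ be vector spaces over a common field, which we call the left and right sides. If $w$ and $w'$ are on opposite sides, we write $w*w'\in U\otimes V$ for their tensor product with the left vector placed first. For $j\ge2$, a \emph{cycle of length $2j$} in $(U,V)$ is a sequence of non-zero vectors $w_0,\ldots,w_{2j-1}$ whose even-indexed terms are distinct elements of $U$ and whose odd-indexed terms are distinct elements of $V$. We put $w_{2j}=w_0$ and call $w_{i-1}*w_i$, for $1\le i\le 2j$, the \emph{edge tensors} of the cycle.

For $S\subset U\otimes V$, let $G(S)$ be the bipartite graph with an edge between the lines $\langle u\rangle\subset U$ and $\langle v\rangle\subset V$ whenever $u\otimes v$ is a non-zero element of $S$. We ignore isolated vertices. Over $\F_2$, we identify a line with its non-zero vector.

\begin{proposition}\label{forest}
Let $U$ and $V$ be vector spaces over $\F_2$.
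\begin{enumerate}
\item[(a)] Let $u_1\otimes v_1,\ldots,u_m\otimes v_m$ be non-zero tensors such that, for each $i$, either $u_i\notin\langle u_1,\ldots,u_{i-1}\rangle$ or $v_i\notin\langle v_1,\ldots,v_{i-1}\rangle$. Then their span $S$ has dimension $m$ and $G(S)$ is a forest.
\item[(b)] If the left and right vectors of a cycle span spaces of dimensions $a$ and $b$, then its edge tensors span a space of dimension at least $a+b$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (a) by induction. By symmetry, suppose that $v_m\notin V'=\langle v_1,\ldots,v_{m-1}\rangle$. The span $S'$ of the first $m-1$ tensors lies in $U\otimes V'$, so it does not contain the last one. If $u\otimes v\in S\setminus S'$, then reducing modulo $U\otimes V'$ gives $u=u_m$ and $v\notin V'$. Thus $G(S)$ is obtained from $G(S')$ by attaching leaves to $u_m$.

For (b), there are $a+b-1$ indices $1\le i<2j$ such that $w_i$ is outside the span of the earlier vectors on its side. The corresponding tensors $w_{i-1}*w_i$ satisfy the hypothesis of (a). Since the graph of their span is a forest, that span cannot contain all of the edge tensors.
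\end{proof}

The next proposition concerns cycles of rational functions.

\begin{proposition}\label{three}
Let $R=\F_2(T_1,\ldots,T_r)$, viewed as an $\F_2$-space, and let $\omega_0=1,\omega_1,\ldots,\omega_{2j-1}$ be a cycle in $(R,R)$. If the products $\omega_{i-1}\omega_i$, for $1\le i\le 2j$, span $\langle T_1,\ldots,T_r\rangle$, then the edge tensors span a subspace of $R\otimes_{\F_2}R$ of dimension at least $r+3$.
\end{proposition}

\begin{proof}
Multiplication maps the span of the edge tensors onto $\langle T_1,\ldots,T_r\rangle$. Let $N$ be its kernel and $\kappa=\dim N$. We must show that $\kappa\ge3$. Choose bases $\alpha_1,\ldots,\alpha_a$ and $\beta_1,\ldots,\beta_b$ for the spans of the left and right vectors. By Proposition~\ref{forest}(b), $a+b\le r+\kappa$.

Let $Z$ be a new indeterminate and let $\mathfrak p$ be the kernel of the ring homomorphism
\[
\F_2[X_1,\ldots,X_a,Y_1,\ldots,Y_b]\to R(Z),\qquad X_i\mapsto Z\alpha_i,\quad Y_i\mapsto Z^{-1}\beta_i.
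\]
The image contains $Z,T_1,\ldots,T_r$, so it has transcendence degree $r+1$. Hence $\mathfrak p$ is a prime ideal of height $a+b-r-1\le\kappa-1$.

In the chosen bases, each non-zero element of $N$ is a bilinear form in $X$ and $Y$ that lies in $\mathfrak p$. Such a form is irreducible, since otherwise it would be the product of a linear form in $X$ and a linear form in $Y$, neither of which can lie in $\mathfrak p$. A prime of height one in a polynomial ring is principal, so $\mathfrak p$ has height at least $\min(\kappa,2)$. Therefore $\min(\kappa,2)\le\kappa-1$, which forces $\kappa\ge3$.
\end{proof}

Finally, we describe what happens to a forest when a generic multiple of one more rank-one tensor is added.

\begin{proposition}\label{unicyclic}
Let $U$ and $V$ be $\F_2$-spaces, let $P\subset U\otimes V$ be a subspace for which $G(P)$ is a forest and suppose that $f\otimes g\notin P$. Extend scalars to $\F_2(\Theta)$, where $\Theta$ is an indeterminate, and put
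\[
P^+=P\cup(P+\Theta f\otimes g).
\]
Then $G(P^+)$ has at most one cycle. Moreover, every rank-one element of $P^+$ has the form $(u+\Theta u')\otimes(v+\Theta v')$ with $u,u'\in U$ and $v,v'\in V$.
\end{proposition}

\begin{proof}
Suppose that $\sigma\in P$ is non-zero and $\sigma+\Theta f\otimes g$ has rank one. Setting $\Theta=0$ in the $2\times2$ minors shows that $\sigma=f'\otimes g'$ for some $f'\in U$ and $g'\in V$. If $f'\ne f$ and $g'\ne g$, then the sum has rank two. Since $\sigma\ne f\otimes g$, exactly one of $f'=f$ and $g'=g$ holds. The rank-one elements of $P^+\setminus P$ are therefore $\Theta f\otimes g$ and tensors of the form
\[
f\otimes(\Theta g+g')\quad\text{with }g'\notin\{0,g\},
\qquad
(\Theta f+f')\otimes g\quad\text{with }f'\notin\{0,f\}.
\]
The lines $\langle\Theta g+g'\rangle$ and $\langle\Theta f+f'\rangle$ are distinct from each other and from all lines defined over $\F_2$, so they are leaves. Thus $G(P^+)$ is obtained from a forest by adding one edge and some leaves.
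\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $k\ge2$. Let $M$ be a power of two, to be chosen in terms of $k$, and let $q$ be a large power of $2^{2k}$. All implied constants will depend only on $k$. Put $K=\F_q$ and $L=\F_{q^3}$, and take $\F_2$-spaces $W_1$ and $W_2$ with
\[
|W_1|=Mq^2,\qquad |W_2|=q^{1-\frac1{2k}}.
\]
Let $\Lambda_1:L\to W_1$ and $\Lambda_2:L\otimes_KL\to W_2$ be independent uniformly random $\F_2$-linear maps. With $W=W_1\times W_2$, define the $\F_2$-bilinear map
\[
B:L\times L\to W,\qquad B(x,y)=\big(\Lambda_1(xy),\,\Lambda_2(x\otimes y)\big).
\]
Let $\mathcal G$ be the bipartite graph between two copies of $L\times W$ in which $(x,a)$ is joined to $(y,b)$ if
\[
a+b=B(x,y).
\]
This way of defining a graph is standard (see, for example,~\cite{LW}). Whatever $B$ is, $\mathcal G$ is $q^3$-regular and has $2Mq^{6-1/2k}$ vertices.

For a cycle $w_0,\ldots,w_{2j-1}$ in $(L,L)$, write
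\[
d_i=w_{i-1}w_i\in L,\qquad \tau_i=w_{i-1}*w_i\in L\otimes_KL\qquad(1\le i\le2j).
\]
Call the cycle \emph{null} if $\Lambda_1(d_i)=0$ and $\Lambda_2(\tau_i)=0$ for all $i$, that is, if $B$ vanishes on each of its edges.

\begin{claim}\label{local}
If $\mathcal G$ contains $C_{2j}^*$, then there is a null cycle of length $2j$.
\end{claim}

\begin{proof}
Let the two sides of the copy be $(x_h,a_h)$ and $(y_i,b_i)$, where $0\le h,i\le j$ and the dominating edge joins the vertices of index $0$. Distinct neighbors of a vertex of $\mathcal G$ have distinct first coordinates, so the $x_h$ are distinct, as are the $y_i$. Suppose that $(x_h,a_h)$ and $(y_i,b_i)$ are consecutive on the copy of $C_{2j}$. Together with the dominating edge, they form a quadrilateral, and adding its four edge equations gives
\[
B(x_h+x_0,\,y_i+y_0)=0.
\]
The vectors $x_h+x_0$ and $y_i+y_0$, for $1\le h,i\le j$, therefore form a null cycle.
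\end{proof}

Following Blokhuis and Lavrauw~\cite{BL}, we call an $\F_2$-subspace of a $K$-space \emph{scattered} if no two of its non-zero elements are proportional over $K$. We call a cycle scattered if the $\F_2$-span of its products $d_i$ is scattered.

\begin{claim}\label{scattered}
With probability at least $1-M^{-2}$, every null cycle is scattered.
\end{claim}

\begin{proof}
It suffices that $\ker\Lambda_1$ be scattered. There are fewer than $q^4$ pairs $(d,\lambda)$ with $d\in L^\times$ and $\lambda\in K\setminus\F_2$. For each of them, $d$ and $\lambda d$ are independent over $\F_2$, so both lie in the kernel with probability $M^{-2}q^{-4}$.
\end{proof}

Say that a cycle has \emph{ranks} $(r,s)$ if the $\F_2$-spans of the $d_i$ and of the $\tau_i$ have dimensions $r$ and $s$, respectively. Multiplication is a $K$-linear map $L\otimes_KL\to L$ sending $\tau_i$ to $d_i$, so $1\le r\le s\le2j$. The main step of the proof is the following count, which involves no randomness.

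\begin{lemma}\label{count}
For $2\le j\le k$, the number of scattered cycles of length $2j$ in $(L,L)$ with ranks $(r,s)$ is $O(q^{2r+s})$.
\end{lemma}

\begin{proof}
For each such cycle, choose a basis $t=(t_1,\ldots,t_r)$ for the $\F_2$-span of the $d_i$. Then $d_i=\ell_i(t)$ for some non-zero linear forms $\ell_i\in\F_2[T_1,\ldots,T_r]$ which together span $\langle T_1,\ldots,T_r\rangle$. There are $O(1)$ possibilities for $(\ell_1,\ldots,\ell_{2j})$, so we fix one that occurs. Define rational functions by $\omega_0=1$ and $\omega_i=\ell_i/\omega_{i-1}$. Then
\begin{equation}\label{param}
w_i=w_0^{(-1)^i}\omega_i(t),
\end{equation}
so the cycle is determined by $(w_0,t)\in L^{r+1}$. Since $w_{2j}=w_0$, the point $t$ satisfies
\begin{equation}\label{close}
\ell_1\ell_3\cdots\ell_{2j-1}=\ell_2\ell_4\cdots\ell_{2j}.
\end{equation}
If~\eqref{close} is not a polynomial identity, then there are $O(|L|^{r-1})$ choices for $t$. This gives $O(q^{3r})$ cycles, which is enough since $r\le s$.

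We may therefore assume that~\eqref{close} is an identity. By unique factorization,
\begin{equation}\label{balanced}
\{d_1,d_3,\ldots,d_{2j-1}\}=\{d_2,d_4,\ldots,d_{2j}\}\quad\text{as multisets.}
\end{equation}
We distinguish three cases.

\medskip\noindent
\emph{Case 1: $s\ge r+3$.} By~\eqref{param}, there are at most $q^{3r+3}\le q^{2r+s}$ cycles.

\medskip\noindent
\emph{Case 2: $s\in\{r+1,r+2\}$.} We have $\omega_{2j}=1$, and~\eqref{param} shows that $\omega_0,\ldots,\omega_{2j-1}$ are distinct within each parity class. They therefore form a cycle to which Proposition~\ref{three} applies. Write its edge tensors as $\xi_i\otimes\eta_i$. These span a space of dimension greater than $s$, so there is a set $I\subset\{1,\ldots,2j\}$ with
\[
\sum_{i\in I}\tau_i=0\qquad\text{but}\qquad\sum_{i\in I}\xi_i\otimes\eta_i\ne0.
\]
Fix one of the $O(1)$ possibilities for $I$. Applying the $K$-linear map $x\otimes y\mapsto x^qy$ to the first sum and using~\eqref{param}, we obtain
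\[
\sum_{i\in I}\xi_i(t^q)\,\eta_i(t)=0,\qquad\text{where }t^q=(t_1^q,\ldots,t_r^q).
\]
Let $T'$ be a second set of $r$ indeterminates. Since $R\otimes_{\F_2}R$ embeds in $\F_2(T',T)$, the rational function $\sum_{i\in I}\xi_i(T')\eta_i(T)$ is non-zero. Clearing its denominators, which are products of the forms $\ell_i$, gives a non-zero polynomial $\Phi(T',T)$ of degree $O(1)$ with $\Phi(t^q,t)=0$. When $q>\deg\Phi$, distinct monomials stay distinct under the substitution $T'=T^q$. Thus $\Phi(T^q,T)$ is a non-zero polynomial of degree $O(q)$. This leaves $O(q|L|^{r-1})$ choices for $t$, and hence $O(q^{3r+1})=O(q^{2r+s})$ cycles.

\medskip\noindent
\emph{Case 3: $s=r$.} Here we need the bound $O(q^{3r})$. Let $S_i$ be the $\F_2$-span of $\tau_1,\ldots,\tau_i$ and let $S=S_{2j}$. Multiplication is injective on $S$. Consequently $S$ is scattered and, by~\eqref{balanced}, each edge tensor equals another whose index has the opposite parity.

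We first show that
\begin{equation}\label{two}
G(S)\text{ has at least two cycles,}
\end{equation}
where the vertices of $G(S)$ are $K$-lines. The lines $\langle w_0\rangle,\ldots,\langle w_{2j}\rangle$ form a closed walk in $G(S)$. Cyclically consecutive edge tensors are distinct, and so not proportional, which means that the walk never backtracks. If $G(S)$ had at most one cycle, the walk would have to go round that cycle in a fixed direction. But $\tau_1=\tau_i$ for some even $i$, so some edge is traversed in both directions. This proves~\eqref{two}.

Now choose $w_0,w_1,\ldots$ in order. Call an index $i\in\{1,\ldots,2j\}$ \emph{forced} if $\tau_i\in S_{i-1}$ and \emph{free} otherwise. There are exactly $r$ free indices, and we may fix which they are. At a forced index there are $O(1)$ choices for $w_i$, since $w_{i-1}$ and $\tau_i$ determine it. Call a free index $i$ \emph{critical} if $i+1$ is forced. In that case, for some $\varepsilon\in\F_2$,
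\begin{equation}\label{critical}
0\ne w_i*(w_{i+1}+\varepsilon w_{i-1})=\tau_{i+1}+\varepsilon\tau_i\in S_{i-1}.
\end{equation}
A rank-one tensor determines its factors up to scalars in $K$, so there are only $O(q)$ choices for $w_i$. If there are at least two critical indices, the number of cycles is therefore
\[
O\big(q^3\cdot q^{3(r-2)}\cdot q^2\big)=O(q^{3r-1}).
\]
The index $1$ is free and the index $2j$ is forced. Hence the only remaining possibility is that the free indices are $1,\ldots,r$, with $r$ critical. Each choice of $w_0,\ldots,w_{r-1}$ then extends to $O(q)$ cycles, and we must save one more factor of $q$.

Take symbols $e_0,\ldots,e_{r-1}$, and let $U$ and $V$ be the $\F_2$-spaces having the even-indexed and the odd-indexed symbols as their bases. Let $P\subset U\otimes V$ be spanned by the tensors $e_{i-1}*e_i$ for $1\le i<r$. By Proposition~\ref{forest}(a), $G(P)$ is a forest. We consider the substitution
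\[
e_i\mapsto w_i\in L\cong K^3\quad(0\le i<r),\qquad\Theta\mapsto\theta\in K,
\]
which maps $P$ onto $S_{r-1}$. If $\sigma,\sigma'\in U\otimes V$ and $\sigma+\Theta\sigma'$ has rank at least two over $\F_2(\Theta)$, then some $2\times2$ minor of its image is a non-zero polynomial of bounded degree in $\theta$ and the $3r$ coordinates of the $w_i$. Indeed, we can recover any $2\times2$ minor of $\sigma+\Theta\sigma'$ by sending two symbols on each side to the first two coordinate vectors and all other symbols to zero. The same observation applies to the matrix formed by two linearly independent vectors of the form $u+\Theta u'$ on the same side.

It follows that there are $O(q^{3r-1})$ choices of $w_0,\ldots,w_{r-1}$ for which some element of $P$ of rank at least two has image of rank at most one. These account for $O(q^{3r})$ cycles. For any other choice, the tensor in~\eqref{critical} with $i=r$ is the image of a rank-one element of $P$. Thus $w_r$ is the image of $\Theta g$ for some $\theta\in K^\times$ and some non-zero vector $g$ in $U$ or $V$, according to the parity of $r$. Fix one of the $O(1)$ possibilities for $g$. The tuple
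\[
(w_0,\ldots,w_{r-1},\theta)\in K^{3r+1}
\]
now determines the cycle up to $O(1)$ choices.

We have $e_{r-1}*g\notin P$, since otherwise $\theta^{-1}\tau_r\in S_{r-1}$ and $\tau_r\notin S_{r-1}$ would be distinct proportional non-zero elements of $S$. Proposition~\ref{unicyclic} therefore applies to
\[
P^+=P\cup(P+\Theta\,e_{r-1}*g),
\]
and the substitution maps $P^+$ bijectively onto $S_r=S$. By the observation about minors, for all but $O(q^{3r})$ tuples both of the following hold:
\begin{enumerate}
\item every element of $P^+$ of rank at least two has image of rank at least two;
\item any two linearly independent vectors of the form $u+\Theta u'$ on the same side have linearly independent images.
\end{enumerate}
The first condition says that every edge of $G(S)$ comes from an edge of $G(P^+)$. The second implies that two edges of $G(S)$ share a vertex exactly when the corresponding edges of $G(P^+)$ share a vertex on that side. So, if both hold, $G(S)$ is isomorphic to a subgraph of $G(P^+)$ and has at most one cycle, contradicting~\eqref{two}. Only the $O(q^{3r})$ exceptional tuples can therefore occur, which completes the proof of the lemma.
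\end{proof}

Let $\mathcal F$ be the set of scattered null cycles of length at most $2k$. A cycle with ranks $(r,s)$ is null with probability
\[
|W_1|^{-r}|W_2|^{-s}=M^{-r}q^{-2r-s+s/2k}.
\]
Since $r\ge1$ and $s\le2k$, Lemma~\ref{count} gives
\[
\E[|\mathcal F|]=O(q/M).
\]
On the other hand, for any $\lambda\in K^\times$, multiplying the left vectors of a cycle by $\lambda$ and its right vectors by $\lambda^{-1}$ changes none of the $d_i$ or $\tau_i$. Different values of $\lambda$ give different sequences. So, if $\mathcal F$ is non-empty, then $|\mathcal F|\ge q-1$. By Markov's inequality,
\[
\mathbb P[\mathcal F\ne\emptyset]\le\frac{\E[|\mathcal F|]}{q-1}=O(1/M).
\]
Together with Claim~\ref{scattered}, this shows that, for a sufficiently large $M=M(k)$, some choice of $\Lambda_1$ and $\Lambda_2$ has no null cycle of length at most $2k$. By Claim~\ref{local}, the resulting graph $\mathcal G$ contains none of $C_4^*,\ldots,C_{2k}^*$. It has $n=2Mq^{6-1/2k}$ vertices and
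\[
\frac{nq^3}{2}=\Omega\left(n^{1+\frac{6k}{12k-1}}\right)=\Omega\left(n^{\frac32+\frac1{24k-2}}\right)
\]
edges. Consecutive admissible values of $n$ differ by a factor depending only on $k$, so adding isolated vertices gives the bound for all $n$. This proves Theorem~\ref{main}.

\end{document}
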